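\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Nn}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Fb}{\mathfrak B}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The Gailitis--Damburg resonances of $H^-$-like ions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the excited thresholds of three-body Coulomb ions such as $H^-$, $Ps^-$ and $H_2^+$. Gailitis and Damburg predicted in 1963 that the linear Stark effect produces infinite geometric series of resonances at these thresholds. A reduction of Born--Oppenheimer type proves this for the full Hamiltonian, at each excited threshold and in each symmetry sector with a supercritical dipole, for all mass ratios outside a discrete set.
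\end{abstract}

\maketitle

\section{Introduction}

We study an ion made of three unit charges, two of which are identical, near the energy at which it breaks up into an excited hydrogen-like atom and a free particle.

The excited levels of the atom are degenerate. The field of the distant particle therefore splits them at first order, and the particle feels a matrix potential $A/r^2$ \cite{Se}. Gailitis and Damburg \cite{GD} concluded that an eigenvalue $-\frac14-s^2$ of $A$ gives infinitely many resonances. Their distances to the threshold should decrease in the ratio $e^{2\pi/s}$, and the scattering data should oscillate in the logarithm of the energy. The prediction rests on a truncation to finitely many channels. It is supported by computations, see \cite{TW} and, for recent ones, \cite{WMSZ}.

To our knowledge it has not been proved for the three-body Hamiltonian, for any masses. With an infinitely heavy nucleus, $H^-$ has one bound state \cite{Hi} and one further state of unnatural parity \cite{GP}. Logarithmic accumulation of eigenvalues is known for one-body inverse square potentials \cite{KS}, and a geometric law is known for a zero-range model of the Efimov effect \cite{FFT}. These are self-adjoint problems at the bottom of the essential spectrum. The closest work is that of Skibsted and Wang \cite{SW}, who analyse embedded two-cluster thresholds by the Grushin method, on the physical sheet.

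At an embedded threshold there is a real obstacle. A slow incoming particle can de-excite the atom and leave at high speed. If this happened with probability one, nothing would be reflected into the dipole channel and there would be no series. The problem has no small parameter that excludes this.

We prove (see Theorem \ref{main}) that, for all masses, the resolvent continues to the whole logarithmic cover of a punctured neighborhood of the threshold. For all mass ratios outside a discrete set, we prove that the predicted resonances exist, that their number obeys the predicted law, and that a single supercritical channel gives an asymptotically geometric series. The logarithmic oscillations on the real axis follow (Corollary \ref{osc}). We do not locate the exceptional set, so no prescribed numerical mass ratio is certified. We do not determine the ratio of width to binding energy either, nor the sheet on which the series lies. Embedded eigenvalues count as resonances.

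The starting point is the method used by Grecchi, Kova\v r\'\i k, Martinez, Sacchetti and Sordoni \cite{GKMSS} for the Stark effect on $H_2^+$ (see also \cite{KMSW}). One distorts the operator analytically, and reduces it by a Grushin problem to finitely many states of the fast variable. Here the slow variable is the position of the distant particle, and its inverse distance takes the place of the semiclassical parameter.

We solve the reduced problem by a Laplace transform, as is classical for Yukawa potentials \cite{Ma}, with estimates of Ovsyannikov type \cite{Ov}. The solutions are then attached to a space of exponentially decaying functions, in the manner of \cite{NP}.

The new idea concerns total absorption. We continue the mass parameter to imaginary values. The dipole then weakens, and every channel becomes subcritical. Returning on the other side of the critical points exchanges incoming and outgoing waves. So the reflected wave vanishes identically in the masses only if the incident wave does, and this can be excluded at large imaginary parameter.

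Section 2 describes the model and the matrix $A$. Section 3 defines the resonances and computes an index. Section 4 constructs the reduced problem and continues the resolvent. Section 5 compares the reduced problem with its limit at the threshold. Section 6 contains the continuation in the masses. Section 7 collects the results.

\subsection{Notations}
\begin{itemize}
\item[-] $H_t$ is the Hamiltonian \eqref{H}, $K_t$ its distortion, and $\lambda=(1-t^2)^{-1}$;
\item[-] $E_n=-1/(2n^2)$, $\gamma=e^{i\pi/8}$ and $w_0=\gamma^2E_n$, where $n\ge2$ is fixed;
\item[-] $\E$ is the space of threshold channels, and $N=\dim\E$;
\item[-] $\X$ and $\Y$ are the weighted spaces \eqref{XY};
\item[-] $p_j=-i\nabla_{r_j}$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $p^2=p\cdot p$ also for complex $p$;
\item[-] $\ell$ is the operator on $L^2(S^2)$ that equals $l$ on harmonics of degree $l$.
\end{itemize}

\section{The model}

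\subsection{The three-body problem}
Let the identical particles have mass $m$, and let $r_1,r_2\in\R^3$ be their positions relative to the third one, of mass $M$. Put $t=m/(m+M)\in[0,1)$. When the reduced mass is $1$, the Hamiltonian is
\begin{equation}\label{H}
H_t=T_t+V_1+V_2+V_3,\qquad T_t=\tfrac12p_1^2+\tfrac12p_2^2+t\,p_1\cdot p_2,
\end{equation}
with $V_1=-1/|r_1|$, $V_2=-1/|r_2|$ and $V_3=1/|r_1-r_2|$. We set $I=V_2+V_3$.

Fix a sign $\varepsilon$ and write $u^\sharp(r_1,r_2)=\varepsilon u(r_2,r_1)$. A \emph{sector} consists of the functions with $u^\sharp=u$, a given parity, and a given total angular momentum $L$ with third component $0$. One sector is fixed throughout.

\subsection{Effective potential}
In the Jacobi coordinates $x=r_1$, $y=r_2-tr_1=r\omega$, $\omega\in S^2$, we have
\[
T_t=-\tfrac12\Delta_x-\tfrac1{2\lambda}\Delta_y,\qquad
I=\sum_{j\ge1}\big((1-t)^j-(-t)^j\big)\frac{|x|^j}{r^{j+1}}\,\mathsf P_j\Big(\frac{x\cdot\omega}{|x|}\Big)
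\]
for small $|x|/r$, where $\mathsf P_j$ is the Legendre polynomial. Let $\E$ be the space of functions $v(x,\omega)$ that have the angular momentum and parity of the sector and lie, as functions of $x$, in the $n$-th eigenspace of hydrogen. Its dimension $N$ is finite, and we assume $N\geq1$. The \emph{dipole matrix} $A(\lambda)$ is the compression to $\E$ of
\[
\ell(\ell+1)+2\lambda\,x\cdot\omega .
\]
By Rellich's theorem, its eigenvalues $a_j(\lambda)$ and orthonormal eigenvectors $e_j(\lambda)$ can be chosen analytic in $\lambda\in\R$.

We call $t$ \emph{critical} if some $a_j$ equals $-\frac14$. For noncritical $t\in[0,1)$ we number the channels so that $a_j+\frac14=\nu_j^2$, with
\[
\nu_j=is_j,\ s_j>0\quad(j\le d),\qquad \nu_j>0\quad(j>d).
\]
The first $d$ channels are called \emph{supercritical}.

\begin{lemma}\label{dip}
\begin{itemize}
\item[i.] The function $a_j+\frac14$ is positive at $0$ and has at most one zero $\lambda_j>0$. At such a zero, $a_j'(\lambda_j)<0$.
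\item[ii.] No $\lambda_j$ equals $1$.
\item[iii.] If $L=0$, then $d\ge1$ for all $n\ge2$ and $t\in[0,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $A(0)\ge0$ and $\lambda a_j'=a_j-\langle e_j,\ell(\ell+1)e_j\rangle\le a_j$. This gives i.

Let $D_j$ be the representation of spin $j$. By \cite{Pa}, the $n$-th eigenspace is $D_j\otimes D_j$ with $2j=n-1$, and the compression of $x$ is $\frac{3n}2(\mathbf J^{(1)}-\mathbf J^{(2)})$ for a suitable order of the factors. Evaluation at the north pole identifies the sum of the spaces $\E$ for the two parities with the subspace of weight zero in $D_L^*\otimes D_j\otimes D_j$. There $\ell(\ell+1)$ becomes the Casimir operator of the tensor product, so that
\[
A(\lambda)=J_+J_-+3n\lambda\,(J^{(1)}_3-J^{(2)}_3).
\]
In each factor take the basis obtained by applying powers of the lowering operator to a highest weight vector. The raising and lowering operators then have integer matrices, and hence so does $A(1)$. Its eigenvalues are algebraic integers, and $-\frac14$ is not one. This gives ii.

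For $L=0$, the product vector with weights $(-j,j)$ gives $A(\lambda)$ the expectation $(n-1)(1-3n\lambda)<-\frac14$.
\end{proof}

\subsection{Physical examples}
The ions $H^-$, $Ps^-$ and $H_2^+$ correspond to $t\approx1/1837$, $t=1/2$ and $t\approx1836/1837$. For $n=2$ and parity $(-1)^L$, the eigenvalues of $A$ are
\[
L(L+1)+1\pm\sqrt{(2L+1)^2+36\lambda^2},
\]
together with $L(L+1)$ if $L\ge1$ \cite{Se,GD}. Thus $d=1$ exactly when $L(L+1)<6\lambda+\frac34$. At $\lambda=1$, the ratio $e^{2\pi/s_1}$ is about $17.4$ for $L=0$ and $29.3$ for $L=1$.

\section{Analytic distortion and Grushin problem}

\subsection{Analytic distortion}
Let $\mathcal D$ be the set of functions in the sector that are a polynomial times $e^{-r_1^2-r_2^2}$. For $t\in[0,1)$ write
\[
z=E_n-k^2/(2\lambda),
\]
so that $\im z>0$ corresponds to $-\pi/2<\arg k<0$.

\begin{definition}
A resonance is a pole of the continuation in $k$ of some matrix element $\langle\phi,(H_t-z)^{-1}\psi\rangle$, $\phi,\psi\in\mathcal D$, to the logarithmic cover of a punctured disc around $k=0$.
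\end{definition}

We set
\[
K_t=T_t+\gamma(V_1+V_2+V_3),\qquad \kappa=\gamma k,\qquad w=\gamma^2z=w_0-\kappa^2/(2\lambda),
\]
and $\psi_\gamma=\gamma^3\psi(\gamma\,\cdot)$. By the Balslev--Combes theorem \cite{BC}, if $\im z>0$ then $K_t-w:H^2\to L^2$ is invertible and
\begin{equation}\label{BC}
\langle\phi,(H_t-z)^{-1}\psi\rangle=\gamma^2\langle\phi_{\bar\gamma},(K_t-w)^{-1}\psi_\gamma\rangle .
\end{equation}
With $\rho=\langle r_1\rangle+\langle r_2\rangle$ and $\delta>0$ small, we work in the sector subspaces
\begin{equation}\label{XY}
\X\subset e^{-\delta\rho}H^2(\R^6),\qquad \Y\subset e^{-\delta\rho}L^2(\R^6).
\end{equation}
The vectors $\psi_\gamma$ are dense in $\Y$. Indeed, if a function in $e^{\delta\rho}L^2$ annihilates them, then its product with the Gaussian has an entire Fourier transform with zero Taylor series. The same holds with $\bar\gamma$.

We allow complex $t$ in the open set
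\[
\T=\{|\re t|<1,\ |\arg(1-t^2)|<\pi/8\}\supset[0,1)\cup i\R .
\]
Up to Section 5, $t$ stays in a compact set $\T_0\subset\T$, on which constants may depend.

The operator $h=-\frac12\Delta_x-\gamma/|x|$ has spectrum $[0,\infty)\cup\{\gamma^2E_{n'}:n'\ge1\}$. Its Riesz projection at $w_0$ is $P=\Phi\Phi^T$, where $\Phi:\C^{n^2}\to L^2(\R^3)$ is given by the dilates of a real orthonormal basis of eigenfunctions. We identify $\E$ with its dilate. We write $P_j$ for $P$ acting in the variable $r_j$.

\begin{lemma}\label{CT}
For $b\in\C^3$ let $h^b=\frac12(-i\nabla_x+b)^2-\gamma/|x|$. The spectrum of $h^b$ in the half plane $\re w<-\frac12|\im b|^2$ is contained in $\{\gamma^2E_{n'}\}$. For small $b$, the eigenvalue $w_0$ is semisimple, with projection $P^b=e^{-ib\cdot x}Pe^{ib\cdot x}$.
\end{lemma}

\begin{proof}
This is the argument of \cite{CT}. The kinetic term has no spectrum in the half plane and the potential is relatively compact, so the spectrum there is discrete. Real changes of $b$ are unitary equivalences. By analyticity, the discrete eigenvalues do not move when $b$ is replaced by $\xi b$, $0\le\xi\le1$. The formulas for $P^b$ and $h^bP^b=w_0P^b$ extend from real $b$.
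\end{proof}

After Fourier transformation in $r_2$, the operator $T_t+\gamma V_1$ has the fibers $h^{tp}+p^2/(2\lambda)$, $p\in\R^3$.

\subsection{The Grushin problem}

\begin{proposition}\label{index}
For all small $\delta>0$ and $t\in\T_0$, the operator $K_t-w_0:\X\to\Y$ is Fredholm of index $-N$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We first move the threshold away. With $\beta=\eta/\lambda$ and $\eta>0$ small, set
\[
\widetilde K=K_t+\beta(P_1+P_2),\qquad \widetilde K_j=T_t+\gamma V_j+\beta P_j\ \ (j=1,2),\qquad \widetilde K_3=T_t+\gamma V_3 .
\]
Let $w=w_0-\zeta/\lambda$ with $\zeta\ge0$. The fibers of $T_t+\gamma V_1-w$ are $h^{tp}-w_0+\mu$, where $\mu=(\zeta+p^2/2)/\lambda$. We have $\re\mu\ge\frac12|\im tp|^2$, and $\mu$ is not a real multiple of $\gamma^2$ unless $\mu=0$. By Lemma \ref{CT}, the fibers are invertible unless $\zeta=0$ and $p=0$.

Away from that point the inverses are uniformly bounded, so adding $\beta P$ preserves invertibility. Near it, the inverse is $\mu^{-1}P^{tp}+\Oo(1)$, and
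\begin{equation}\label{bs}
1+\beta\Phi^T(h^{tp}-w_0+\mu)^{-1}\Phi=1+\eta\,\frac{1+\Oo(|p|)}{\zeta+p^2/2}+\Oo(\eta)
\end{equation}
is an invertible matrix. At the point itself, $h-w_0+\beta P$ is invertible. Hence $\widetilde K_1-w$ and $\widetilde K_2-w$ are invertible. So is $\widetilde K_3-w$, whose real part is strictly positive.

Let $\sum_{j=1}^3\chi_j^2=1$ be a Ruelle--Simon partition of unity \cite{CFKS}: $\chi_j$ is smooth and homogeneous of degree $0$ at infinity, and on its support the potentials other than $V_j$ tend to $0$ at infinity. The operators $(\widetilde K-\widetilde K_j)\chi_j$, $\chi_j(\widetilde K-\widetilde K_j)$ and $[\widetilde K_j,\chi_j]$ are compact from $H^2$ to $L^2$. So $\sum\chi_j(\widetilde K_j-w)^{-1}\chi_j$ is a parametrix of $\widetilde K-w$.

For large $\zeta$, $\widetilde K-w$ has strictly positive real part. Thus $\widetilde K-w_0$ has index $0$ in each sector. Conjugation by the weights changes $\widetilde K$ and $\widetilde K_1$ by $\Oo(\delta)$, as operators from $H^2$ to $L^2$. Therefore $\widetilde K-w_0:\X\to\Y$ has index $0$. Also $\widetilde R=(\widetilde K_1-w_0)^{-1}$ maps $L^2$ to $H^2$ with the weight $e^{2\delta\langle r_1\rangle+\delta\langle r_2\rangle}$.

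\emph{Step 2.} Let $\mathcal K$ be the subspace of $e^{-\delta\langle r_2\rangle}L^2(\R^3;\C^{n^2})$ with the angular momentum and parity of the sector. Put $Uf=\Phi f+(\Phi f)^\sharp$ and $Zf=\widetilde R\Phi f+(\widetilde R\Phi f)^\sharp$. In the sector $U\Phi^T=P_1+P_2$, so $K_t-w_0$ is the Schur complement of the lower right entry of
\[
\mathcal G=\begin{pmatrix}\widetilde K-w_0&\beta U\\ \Phi^T&1\end{pmatrix}:\X\oplus\mathcal K\to\Y\oplus\mathcal K .
\]
Because of the extra decay in $r_1$, the operators $(\gamma I+\beta P_2)\widetilde R\Phi$ and $f\mapsto\Phi^T(\widetilde R\Phi f)^\sharp$ are compact. Hence, modulo compact operators,
\[
\mathcal G\begin{pmatrix}1&-\beta Z\\0&1\end{pmatrix}=\begin{pmatrix}\widetilde K-w_0&0\\ \Phi^T&\mathsf b(p_2)\end{pmatrix},
\]
where $\mathsf b(p_2)=1-\beta\Phi^T\widetilde R\Phi$ is a matrix Fourier multiplier.

\emph{Step 3.} The symbol $\mathsf b(p)$ is the inverse of \eqref{bs} at $\zeta=0$. The matrix $p^2\mathsf b(p)^{-1}$ is holomorphic near $0$ and equals $2\eta$ there. For real $p\neq0$, $\mathsf b(p)$ is invertible, and it tends to $1$ at infinity. So
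\[
\mathsf b(p)=p^2(1+p^2)^{-1}\,\mathsf b_1(p),
\]
with $\mathsf b_1^{\pm1}$ holomorphic and bounded in a tube around $\R^3$. Such multipliers decay exponentially off the diagonal, so they are bounded on $\mathcal K$ for small $\delta$.

It remains to find the index of $-\Delta$ from weighted $H^2$ to weighted $L^2$. There are $N$ partial waves. In the one of degree $l$, $-\Delta$ is injective, and integration from infinity shows that its range is given by the single condition $\int_0^\infty f\,r^{l+2}dr=0$. So the index is $-N$.
\end{proof}

The index remains $-N$ for $w$ in a full disc around $w_0$. The next section supplies the $N$ missing solutions.

\section{Reduced problem}

\subsection{Elimination of the other levels}
In Jacobi coordinates, with $G=2\lambda(h-w_0)$,
\[
2\lambda(K_t-w)=-\partial_r^2-\frac2r\partial_r+G+\kappa^2+\sum_{m\ge2}B_mr^{-m}.
\]
Here $B_2=\ell(\ell+1)+2\lambda\gamma\,x\cdot\omega$, and for $m\geq3$ the operator $B_m$ is the coefficient of $r^{-m}$ in $2\lambda\gamma I$. Note that $PB_2P=A(\lambda)$ on $\E$.

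Let $\sigma_1>0$ be small. For $\kappa=|\kappa|e^{i\varphi}$ on the logarithmic cover, let $C_\kappa$ be the spiral
\[
|\kappa|(1+\xi)e^{i\varphi(1-\xi)},\qquad 0\le\xi\le1,
\]
followed by the segment $[2|\kappa|,\sigma_1]$. It is a simple arc that avoids $-\kappa$ after leaving $\kappa$. Let $C_0=[0,\sigma_1]$. We write $\partial^{-1}$ for integration along $C_\kappa$ from its initial point.

We look for solutions of the form $\int_{C_\kappa}e^{-\sigma r}v(\sigma)d\sigma$. Multiplication by $1/r$ corresponds to $\partial^{-1}$, which leads to the equation
\begin{equation}\label{borel}
(G+\kappa^2-\sigma^2)v+2\partial^{-1}(\sigma v)+\sum_{m\ge2}B_m\partial^{-m}v=0 .
\end{equation}
Let $\Fb_\alpha$ be the space of functions on $\R^3\times S^2$, with the angular momentum and parity of the sector, such that $e^{\alpha(\langle x\rangle+\ell)}v\in L^2$. Let $\Fb^2_\alpha$ be the subspace where also $\Delta_xv\in\Fb_\alpha$.

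\begin{lemma}\label{red}
There are $\alpha_0,\sigma_0>0$ and kernels $\Gamma(\sigma,\sigma'):\E\to\Fb^2_{2\alpha_0}$ and $W(\sigma,\sigma'):\E\to\E$, bounded and holomorphic in $(\sigma,\sigma',\kappa^2,t)$ for $|\sigma|,|\sigma'|,|\kappa|<\sigma_0$, with $P\Gamma=0$ and the following property. Suppose that $f\in L^1(C_\kappa;\E)$ solves
\begin{equation}\label{leg}
\big((\sigma^2-\kappa^2)f'\big)'=Af+\W f,\qquad (\W f)(\sigma)=\int_\kappa^\sigma W(\sigma,\sigma')f(\sigma')d\sigma',
\end{equation}
and that $(\sigma^2-\kappa^2)f$ and $(\sigma^2-\kappa^2)f'$ tend to $0$ at the initial point. Then
\[
v(\sigma)=f(\sigma)+\int_\kappa^\sigma\Gamma(\sigma,\sigma')f(\sigma')d\sigma'
\]
solves \eqref{borel}.
\end{lemma}

\begin{proof}
For small $\alpha_0,\sigma_0$ and $\alpha\le4\alpha_0$, the reduced resolvent $S=(G+\kappa^2-\sigma^2)^{-1}(1-P)$ is bounded from $\Fb_\alpha$ to $\Fb_\alpha^2$. Indeed, it commutes with $\ell$, and it is a contour integral of resolvents of $h$, which tolerate small exponential weights.

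For $m\geq3$, $B_m$ is a polynomial of degree $m-1$ in $\omega$, bounded by $C^m|x|^{m-1}$. It changes $\ell$ by less than $m$. Therefore, for all $m\ge2$,
\begin{equation}\label{ov}
\|B_m\|_{\Fb_\alpha\to\Fb_{\alpha'}}\le\Big(\frac{Cm}{\alpha-\alpha'}\Big)^m,\qquad 0\le\alpha'<\alpha\le4\alpha_0 .
\end{equation}
Write $v=f+g$ with $Pg=0$. The component of \eqref{borel} in $\ker P$ reads
\[
g=-S\Big(2\partial^{-1}(\sigma g)+\sum_{m\geq2}B_m\partial^{-m}(f+g)\Big).
\]
We solve this by iteration. At most $2^j$ terms contain exactly $j$ integrations. In such a term we give each factor $B_m$ the loss $\alpha-\alpha'=2\alpha_0m/j$ in \eqref{ov}. The kernel of the term is an integral over a simplex in the segment $[\sigma',\sigma]$. It is holomorphic, and its norm from $\E$ to $\Fb^2_{2\alpha_0}$ is at most
\[
(Cj)^j\,|\sigma-\sigma'|^{j-1}/(j-1)! .
\]
For small $\sigma_0$ the sum converges, and it defines $\Gamma$.

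Differentiating the $P$ component of \eqref{borel} twice gives \eqref{leg}, with
\[
\W f=PB_2g+\sum_{m\ge3}PB_m\partial^{2-m}(f+g).
\]
By \eqref{ov}, this operator also has a bounded holomorphic kernel if $\sigma_0$ is small. The conditions at the initial point allow us to integrate back twice.
\end{proof}

\subsection{Solutions of the reduced equation}\label{sol}
For $\kappa\ne0$, let $\Ss(\kappa)$ be the space of solutions of \eqref{leg} that are holomorphic at $\sigma=\kappa$. They are the solutions of the Volterra equation
\[
f(\sigma)=f(\kappa)+\int_\kappa^\sigma\frac1{\xi^2-\kappa^2}\int_\kappa^\xi(Af+\W f)\,d\sigma'\,d\xi .
\]
Its iteration converges along $C_\kappa$, since $(\xi-\kappa)^{-1}\int_\kappa^\xi$ is bounded on bounded functions. So $f\mapsto f(\kappa)$ identifies $\Ss(\kappa)$ with $\E$, and $f$ is holomorphic in $(\sigma,\kappa)$.

For $\kappa=0$, let $\Nn$ be a square root of $A+\frac14$ that is diagonal in the basis $(e_j)$, with eigenvalues in $\re\nu\ge-\frac14$. We only use $\lambda$ close to the real axis, where this basis is holomorphic. The kernel
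\begin{equation}\label{GN}
G_\Nn(\sigma,\sigma')=-(\sigma\sigma')^{-1/2}\int_{\max(\sigma,\sigma')}^{\sigma_1}\Big(\frac{\sigma\sigma'}{\xi^2}\Big)^{\Nn}\frac{d\xi}\xi
\end{equation}
defines a right inverse of $\partial_\sigma\sigma^2\partial_\sigma-A$. Its norm in $L^1(d\sigma\,d\sigma')$ is $\Oo(\sigma_1)$, and $\W$ is bounded from $L^1$ to $L^\infty$. So $\|G_\Nn\W\|\le\frac12$ on $L^1$ for small $\sigma_1$, and we define
\[
\Ss_\Nn=\{(1-G_\Nn\W)^{-1}\sigma^{\Nn-1/2}e:\ e\in\E\}.
\]
This space has dimension $N$, and its parametrization is holomorphic in $t$ and in the eigenvalues of $\Nn$, even where they vanish. Its elements satisfy $f=\Oo(\sigma^{-3/4})$ and $f'=\Oo(\sigma^{-7/4})$, so Lemma \ref{red} applies to them.

\subsection{Return to the three-body operator}
For complex $t$ the coordinate $y$ is complex. In the ball $\{y\in\C^3:|y-r_2|\le\eta_0|r_2|\}$ put $r=(y^2)^{1/2}$ and $\omega=y/r$. For small $\eta_0$ we have $\re r\ge|r_2|/2$ and $|r|\le2|r_2|$.

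A normalized spherical harmonic of degree $l$ is bounded by $C(1+l)(|\re\omega|+|\im\omega|)^l$. So, for small $\eta_0$, the elements of $\Fb_{\alpha_0}$ are holomorphic in this ball, with values in $e^{-\alpha_0\langle x\rangle}L^2(\R^3_x)$. Taylor's formula at $y=r_2$ and Cauchy's estimates then allow the substitution $y=r_2-tx$ for $|x|\le\eta_1|r_2|$, if $\eta_1\ll\eta_0$. It costs a constant factor in the $L^2$ or $H^2$ norm in $x$, and the chain rule holds.

Let $\chi$ be a smooth function of $|r_1|$ and $|r_2|$, homogeneous of degree $0$ at infinity. We take it supported in $\{|r_1|\le\eta_1|r_2|,\ |r_2|\ge1\}$ and equal to $1$ on $\{|r_1|\le\eta_1|r_2|/2,\ |r_2|\ge2\}$. For $f$ and $v$ as in Lemma \ref{red}, set
\begin{gather*}
F(x,y)=\int_{C_\kappa}e^{-\sigma r}v(\sigma)\,d\sigma,\\
J_1f=\chi\,F(r_1,r_2-tr_1),\qquad Jf=J_1f+(J_1f)^\sharp .
\end{gather*}

\begin{proposition}\label{jost}
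Choose successively $\sigma_1$, $\delta$ and $\kappa_0$ small enough. For $|\kappa|<\kappa_0$ we have $Jf\in e^{\delta\rho}H^2$ and
\begin{equation}\label{Ek}
(K_t-w)Jf=\int_{C_\kappa}\mathsf E(\sigma)f(\sigma)\,d\sigma ,
\end{equation}
where $\mathsf E(\sigma):\E\to\Y$ is bounded and holomorphic in $(\sigma,\kappa^2,t)$ for $|\sigma|<2\sigma_1$.
\end{proposition}

\begin{proof}
On $C_\kappa$ we have $|e^{-\sigma r}|\le e^{4|\kappa||r_2|}$, which gives the first claim. Integration by parts and \eqref{borel} give
\[
2\lambda(K_t-w)F=e^{-\sigma_1r}\Big(\frac2r\partial^{-1}(\sigma v)+\sum_{m\ge2}\sum_{j=1}^mr^{j-m-1}B_m\partial^{-j}v\Big)\Big|_{\sigma=\sigma_1}.
\]
The kernel of $\partial^{-j}$ is at most $(3\sigma_1)^{j-1}/(j-1)!$. For $|x|\le\eta_1|r_2|$ and $\eta_1$ small, the terms with $m\ge3$ therefore multiply $v$ by at most
\[
\frac C{|r|}\sum_{j\ge1}\frac{(3C\sigma_1|x|)^{j-1}}{(j-1)!}\sum_{i\ge0}\Big(\frac{C|x|}{|r|}\Big)^i\le C'e^{3C\sigma_1|x|}.
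\]
The decay of $v$ in $x$ absorbs this factor when $\sigma_1$ is small. The remaining terms are bounded from $\Fb_{2\alpha_0}$ to $\Fb_{\alpha_0}$. So this contribution decays like $e^{-\sigma_1|r_2|/2}$.

On the support of $\nabla\chi$, either $|r_2|\le2$ or $|x|\ge\eta_1|r_2|/2$. There the factor $e^{-\alpha_0|x|}$ dominates $e^{-\sigma r}$ for all $|\sigma|<2\sigma_1$, if $\sigma_1\ll\alpha_0\eta_1$. So the commutator with $\chi$ also decays exponentially.

Both contributions are integrals of $v$ against holomorphic kernels with values in $\Y$, after symmetrization. Expressing $v$ through $f$ gives \eqref{Ek}.
\end{proof}

\begin{lemma}\label{inj}
If $Jf\in\X$, then $f=0$ in each of the following cases:
\begin{itemize}
\item[i.] $t$ is real and $|\kappa|$ is small, possibly zero;
\item[ii.] $t$ is imaginary and $f\in\Ss_\Nn$, where all eigenvalues of $\Nn$ are positive.
\end{itemize}
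\end{lemma}

\begin{proof}
i. The Jacobi coordinates are real. Apply $P$ to $Jf$ at fixed $y$. For large $|y|$, the cutoff and the exchange term only matter where $|x|\ge c|y|$, and there the eigenfunctions are exponentially small. Hence $\int_{C_\kappa}e^{-\sigma r}f\,d\sigma\in e^{-\delta'r}L^2(dr)$, with $\delta'>0$ independent of small $\kappa$.

Its Laplace transform in $r$ is the Cauchy integral $\int_{C_\kappa}f(\sigma)(\sigma-\zeta)^{-1}d\sigma$, which thus extends holomorphically to $\re\zeta<\delta'$. Since $C_\kappa$ is a simple arc, the jump formula shows that $f=0$ on an initial part of $C_\kappa$. By \eqref{leg}, $f=0$.

ii. Suppose $f=\Oo(\sigma^{\alpha-1/2})$ for some $\alpha>0$, which is true for small $\alpha$. Then $\W f=\Oo(\sigma^{\alpha+1/2})$, and variation of constants gives
\[
f=\sum_{\nu_j<\alpha+1/2}c_j\sigma^{\nu_j-1/2}e_j+\Oo(\sigma^\alpha).
\]
If all $c_j$ vanish, we repeat the argument with $\alpha+\frac12$. If this never stops, $f$ is flat at $0$. Integrating \eqref{leg} from $0$ then gives a contraction in the norm $\sup\sigma^{-\alpha}|f|$ for large $\alpha$, so $f=0$.

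Otherwise $f=\sigma^{\nu-1/2}(e+o(1))$ with $e\ne0$, and $v-f=\Oo(\sigma^{\nu+1/2})$. For bounded $r_1$, $Jf$ is then asymptotic to a nonzero multiple of $|r_2|^{-\nu-1/2}e$. So $Jf\notin\X$.
\end{proof}

By Propositions \ref{index} and \ref{jost}, the map $(u,f)\mapsto(K_t-w)(u+Jf)$ defines Fredholm operators of index $0$,
\[
\B(\kappa):\X\oplus\Ss(\kappa)\to\Y,\qquad \B_\Nn:\X\oplus\Ss_\Nn\to\Y ,
\]
the second one at $w=w_0$. They are holomorphic in their parameters once the second summand is identified with $\E$.

\begin{proposition}\label{cont}
For $t\in[0,1)$ and $\kappa_0$ small, $(K_t-w)^{-1}:\Y\to e^{\delta\rho}L^2$ continues meromorphically to the logarithmic cover of $0<|\kappa|<\kappa_0$. The resonances are exactly the points where $\B(\kappa)$ is not invertible.
\end{proposition}

\begin{proof}
The map $\mathcal J(\kappa):(u,f)\mapsto u+Jf$ is holomorphic, and it is injective by Lemma \ref{inj}. If $\im z>0$, then $C_\kappa$ lies in $\re\sigma>0$, so $Jf\in H^2$. Hence $\B(\kappa)$ is injective, therefore bijective, and
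\[
(K_t-w)^{-1}=\mathcal J(\kappa)\B(\kappa)^{-1}.
\]
The analytic Fredholm theorem continues the right side. Since $\mathcal J$ is injective, it does not annihilate the leading Laurent coefficient of $\B^{-1}$ at a pole. We conclude by \eqref{BC} and density.
\end{proof}

\section{Comparison between the reduced problems at $\kappa\ne0$ and $\kappa=0$}

Here $t\in[0,1)$ is not critical. Let $\Nn_\pm$ be the square root with eigenvalues $\pm is_j$ for $j\le d$ and $\nu_j>0$ for $j>d$. Put
\[
c(\nu)=\frac{2^{\nu-1/2}\,\Gamma(\nu)}{\sqrt\pi\,\Gamma(\nu+\frac12)},
\]
where $\Gamma$ is Euler's function. This number is finite and nonzero for $\re\nu\geq0$, $\nu\ne0$.

For $f$ on $C_\kappa$ and $g$ on $C_0$, we write $f\approx g$ if three $L^1$ norms are $\Oo(|\kappa|^\vartheta)$ for some $\vartheta>0$: that of $f$ on the spiral, that of $g$ on $[0,2|\kappa|]$, and that of $f-g$ on $[2|\kappa|,\sig_1]$.

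\begin{proposition}\label{comp}
There are $N+d$ linearly independent functions $f_j^\pm$ $(j\le d)$ and $f_j^0$ $(j>d)$ such that, for each sign, the $f_j^\pm$ and $f_j^0$ form a basis of $\Ss_{\Nn_\pm}$, and the following holds. For every $\Theta$, when $|\arg\kappa|\le\Theta$ and $|\kappa|$ is small, $\Ss(\kappa)$ has a holomorphic basis $(f_j)$ with
\[
f_j\approx c(is_j)\kappa^{-is_j}f_j^++c(-is_j)\kappa^{is_j}f_j^-\quad(j\le d),\qquad f_j\approx f_j^0\quad(j>d).
\]
\end{proposition}

\begin{proof}
Without $\W$, the $j$-th component of \eqref{leg} is Legendre's equation of degree $\nu_j-\frac12$ in $\zeta=\sigma/\kappa$. We use the following facts about its standard solutions $\mathsf P,\mathsf Q$ \cite[Ch.~14]{DLMF}. The function $\mathsf P$ is regular at $1$, with $\mathsf P(1)=1$. The function $\mathsf Q$ has a logarithmic singularity there, and $(\zeta^2-1)(\mathsf P'\mathsf Q-\mathsf P\mathsf Q')=1$. As $\zeta\to\infty$ with bounded argument,
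\begin{align*}
\mathsf Q&=(2\nu_jc(\nu_j))^{-1}\zeta^{-\nu_j-1/2}(1+\Oo(|\zeta|^{-2})),\\
\mathsf P&=c(\nu_j)\zeta^{\nu_j-1/2}(1+\Oo(|\zeta|^{-\vartheta}))&&(j>d),\\
\mathsf P&=c(\nu_j)\zeta^{\nu_j-1/2}+c(-\nu_j)\zeta^{-\nu_j-1/2}+\Oo(|\zeta|^{-5/2})&&(j\le d),
\end{align*}
where we take $0<\vartheta<\frac12$.

Let $G_\kappa$ be the diagonal right inverse of the Legendre system whose values are bounded at $\kappa$, vanish at $\kappa$ for $j\le d$, and vanish at $\sigma_1$ for $j>d$. Write $\zeta'=\sigma'/\kappa$ and $\zeta_1=\sigma_1/\kappa$, and order points along $C_\kappa$. The kernel of $G_\kappa$ is
\begin{align*}
&\kappa^{-1}\big(\mathsf P(\zeta)\mathsf Q(\zeta')-\mathsf Q(\zeta)\mathsf P(\zeta')\big)\mathbf 1_{\sigma'<\sigma}&&(j\le d),\\
&-\kappa^{-1}\mathsf P(\zeta_<)\big(\mathsf Q(\zeta_>)-\mathsf P(\zeta_>)\mathsf Q(\zeta_1)/\mathsf P(\zeta_1)\big)&&(j>d).
\end{align*}
Let $G_0$ be given by \eqref{GN} for $j>d$, and for $j\le d$ by
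\[
(\sigma\sigma')^{-1/2}\,s_j^{-1}\sin\big(s_j\log(\sigma/\sigma')\big)\mathbf 1_{\sigma'<\sigma}.
\]
Its $L^1$ norm is $\Oo(\sigma_1)$ uniformly in $t$, so we may assume $\|G_0\W\|\le\frac12$.

By the asymptotics above, $G_\kappa=\Oo(|\sigma\sigma'|^{-1/2})$, apart from an integrable logarithm at $\kappa$. On the segment,
\[
G_\kappa-G_0=\Oo\big((\sigma\sigma')^{-1/2}(|\kappa|/\min(\sigma,\sigma'))^\vartheta\big).
\]
So $G_\kappa-G_0$ on the segment, and both kernels on the set where $\min(|\sigma|,|\sigma'|)\le2|\kappa|$, have $L^1$ norm $\Oo(|\kappa|^\vartheta)$. In particular $\|G_\kappa\W\|\le\frac34$ for small $\kappa$.

For $f\in\Ss(\kappa)$, the function $f-G_\kappa\W f$ is a combination of the $\mathsf P(\sigma/\kappa)e_j$. The coefficients are read from $f(\kappa)$ and $f(\sigma_1)$, so they are holomorphic. They determine $f$, and hence they are coordinates on $\Ss(\kappa)$. Let $f_j$ correspond to
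\[
\kappa^{-1/2}\mathsf P(\sigma/\kappa)e_j\quad(j\le d),\qquad c(\nu_j)^{-1}\kappa^{\nu_j-1/2}\mathsf P(\sigma/\kappa)e_j\quad(j>d),
\]
and set
\[
f_j^\pm=(1-G_0\W)^{-1}\sigma^{\pm is_j-1/2}e_j,\qquad f_j^0=(1-G_0\W)^{-1}\sigma^{\nu_j-1/2}e_j .
\]
The free terms satisfy the asserted relations $\approx$. All the solutions are bounded in $L^1$, so $\W$ maps them to bounded functions, and their mass in $|\sigma|\le2|\kappa|$ is $\Oo(|\kappa|^\vartheta)$. We now subtract the integral equations on the segment, where $W$ changes by $\Oo(|\kappa|^2)$, and use $\|G_0\W\|\le\frac12$. This gives the relations $\approx$ for the solutions.

Finally, the range of $G_0-G_{\Nn_\pm}$ lies in $\sigma^{\Nn_\pm-1/2}\E$. So the $f_j^\pm$ and $f_j^0$ belong to $\Ss_{\Nn_\pm}$. They are independent because their free terms are.
\end{proof}

\section{Comparison between real and imaginary mass parameters}

The constants in the next proposition do not depend on $\T_0$.

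\begin{proposition}\label{large}
Let $t=i\tau$ with $\tau$ large enough. Suppose that $(K_t-w_0)u=0$ and $u=u_1+u_1^\sharp$, where
\begin{equation}\label{class}
\langle r_2\rangle^{-1}u_1\in H^1,\qquad p_2u_1\in L^2,\qquad (1-P_1)u_1\in L^2 .
\end{equation}
Then $u=0$.
\end{proposition}

\begin{proof}
Fix $c,q_0>0$ so small that $e^{3c|x|}P^{iq}e^{3c|x|}:L^2\to H^1$ is bounded for $|q|\le q_0$. Let $\Pi_1$ have the fibers $P^{iq}\mathbf 1_{|q|\le q_0}$, where $q=\tau p_2$, and let $\Pi_2$ be the exchanged operator.

\emph{Step 1.} Let $\widehat K=K_t+\Pi_1+\Pi_2$. We show that, uniformly for large $\tau$,
\begin{equation}\label{apr}
\|\psi\|_{H^1}\le C\|(\widehat K-w_0)\psi\|_{H^{-1}},\qquad\psi\in H^1 .
\end{equation}
Put $W_j=\gamma V_j+\Pi_j$ for $j=1,2$ and $W_3=\gamma V_3$. Put $R_0=(T_t-w_0)^{-1}$ and $R_j=(T_t+W_j-w_0)^{-1}$. Taking real parts shows that $R_0$ and $R_3$ are uniformly bounded from $H^{-1}$ to $H^1$.

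The symbol of $R_0$ is $\Oo((1+p_1^2+p_2^2)^{-1})$ and tends to $0$ where $p_1\cdot p_2\neq0$. We claim that, for $j\neq j'$,
\begin{equation}\label{cross}
\|W_jR_0W_{j'}\|_{H^1\to H^{-1}}\to0\qquad(\tau\to\infty).
\end{equation}
For the term $V_jR_0V_{j'}$, approximate the potentials, in the norm $H^1\to H^{-1}$, by bounded ones with compact support, and cut off large momenta. The resulting operator has Hilbert--Schmidt norm at most a constant times the $L^2(\R^6)$ norm of the truncated symbol, which tends to $0$.

For the terms with $\Pi_1$, let $\mathbf 1_\tau$ be the projection on $|p_2|\le q_0/\tau$. It commutes with $R_0$, and $\Pi_1=\mathbf 1_\tau\Pi_1\mathbf 1_\tau$. By Hardy's inequality in $r_2$, its products with $V_2$, $V_3$ and $\Pi_2$ have norm $\Oo(1/\tau)$. The terms with $\Pi_2$ are symmetric. This proves \eqref{cross}.

The fibers of $T_t+W_1-w_0$ are
\[
h^{iq}+\tfrac12q^2+\zeta-w_0+P^{iq}\mathbf 1_{|q|\le q_0},\qquad \zeta=\tfrac12p_2^2 .
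\]
They are invertible for all $q\in\R^3$ and $\zeta\ge0$, by Lemma \ref{CT}. The inverses are bounded on compact sets of $(q,\zeta)$, and for large $\zeta$ by positivity of the real part. For large $|q|$, the Hilbert--Schmidt argument in $\R^3$ shows that the fiber of $V_1R_0V_1$ is small, so the Neumann series converges. Thus $R_1$ and $R_2$ are uniformly bounded on $L^2$, and from $H^{-1}$ to $H^1$ by the resolvent identity.

With $g=(\widehat K-w_0)\psi$, Faddeev's equations \cite{Fa} give
\[
\psi=R_0g-\sum_jR_jW_jR_0g+\sum_{j\ne j'}R_jW_jR_0W_{j'}\psi .
\]
Together with \eqref{cross}, this proves \eqref{apr}.

\emph{Step 2.} Let $\mathsf m=\|e^{-c|r_1|}p_2u\|$, which is finite by \eqref{class}. We have
\begin{equation}\label{hardy}
|I|\le\frac{|r_1|}{|r_2|\,|r_1-r_2|}.
\end{equation}
Hardy's inequality in $r_2$, used once for each denominator, gives $\||p_2|^{-1}e^{-2c|r_1|}Iu\|\le C\mathsf m$. Put $a=\Pi_1u$, so that $a^\sharp=\Pi_2u$. Applying $\Pi_1$ to the equation, fiber by fiber, yields
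\[
\tfrac12(1+\tau^2)\,p_2^2\,a=-\gamma\Pi_1Iu .
\]
Consequently,
\begin{equation}\label{aest}
\|\langle r_1\rangle p_2a\|+\||p_1||p_2|a\|\le C\tau^{-2}\mathsf m,\qquad \|\Pi_1Iu\|\le C\tau^{-1}\mathsf m .
\end{equation}

Let $\psi=u-a-a^\sharp$. Then $\psi\in L^2$. Indeed, $\Pi_1u_1^\sharp\in L^2$, and
\[
(1-\Pi_1)u_1=(1-P_1)u_1+(P_1-\Pi_1)u_1,
\]
where the fibers of $P_1-\Pi_1$ are $\Oo(\tau|p_2|)$. Since $\Pi_1\psi=-\Pi_1a^\sharp$, we find
\[
(\widehat K-w_0)\psi=g_1+g_1^\sharp,\qquad g_1=\gamma\Pi_1Iu-\gamma Ia-\Pi_1a^\sharp .
\]
By \eqref{hardy} and Hardy's inequality, $\|Ia\|_{H^{-1}}+\|\Pi_1a^\sharp\|\le C\|\langle r_1\rangle p_2a\|$. So $\psi\in H^1$ by ellipticity, and \eqref{apr} and \eqref{aest} give $\|\psi\|_{H^1}\le C\mathsf m/\tau$. Finally, using Hardy's inequality for the last term,
\[
\mathsf m\le\|p_2\psi\|+\|p_2a\|+\|e^{-c|r_2|}p_1a\|\le C\mathsf m/\tau .
\]
For large $\tau$ this forces $\mathsf m=0$. So $u$ does not depend on $r_2$, and $u=0$ by \eqref{class}.
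\end{proof}

\begin{proposition}\label{mono}
Let $t_1<1$. For suitable $\T_0$, $\sigma_1$ and $\delta$, both $\B_{\Nn_+}$ and $\B_{\Nn_-}$ are invertible for all but finitely many $t\in[0,t_1]$.
\end{proposition}

\begin{proof}
Fix $\tau$ so large that Proposition \ref{large} holds and $A+\frac14\ge\frac1{16}$ at $t=i\tau$. Let $\Sigma$ be the path from $i\tau$ to $0$ along the imaginary axis, and then to $t_1$ along the real axis. Let $\T_0\subset\T$ be a thin compact neighborhood of $\Sigma$.

At $t=i\tau$ let $\Nn\ge\frac14$ be the positive root. For $f\in\Ss_\Nn$ we have $f=\Oo(\sigma^{-1/4})$ and $v-f=\Oo(\sigma^{3/4})$. So $F=\Oo(r^{-3/4})$, while $(1-P)F$ and, by Cauchy's estimates, $\nabla_yF$ are $\Oo(r^{-7/4})$. These bounds hold with exponential decay in $x$. Hence $J_1f$ satisfies \eqref{class}.

If $(u,f)\in\ker\B_\Nn$, Proposition \ref{large} gives $u+Jf=0$. Lemma \ref{inj} then gives $f=0$, and so $u=0$. As the index is zero, $\B_\Nn$ is invertible at $t=i\tau$.

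Along $\Sigma$, the parameter $\lambda$ is real and increasing. By Lemma \ref{dip}, the path meets finitely many critical points, and $t=0$ is not one of them. So $\lambda$ is a holomorphic local coordinate at each critical point. Near $\lambda_j$ we have
\[
\nu_j=(\lambda_j-\lambda)^{1/2}\,b_j(\lambda),\qquad b_j\ \text{holomorphic},\quad b_j(\lambda_j)>0 .
\]
Continue $\Nn$ along $\Sigma$, letting $\lambda$ pass below every $\lambda_j$. On the real part of $\Sigma$ we arrive at $\Nn_+$. Passing above every $\lambda_j$, we arrive at $\Nn_-$. In both cases $\re\nu_j\ge-\frac14$ in a thin neighborhood of the path.

By \S\ref{sol}, $\B_\Nn$ is holomorphic along each of the two paths. This includes the critical points, where we use $(\lambda_j-\lambda)^{1/2}$ as coordinate. Each family is Fredholm and is invertible at the starting point. By the analytic Fredholm theorem, it fails to be invertible at only finitely many points of the compact path.
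\end{proof}

\section{Main Result}

Propositions \ref{cont}, \ref{comp} and \ref{mono} now combine as follows.

\begin{theorem}\label{main}
Fix $n\ge2$ and a sector with $N\geq1$, and write $z=E_n-k^2/(2\lambda)$.
\begin{itemize}
\item[i.] For every $t\in[0,1)$ there is $k_0>0$ such that the matrix elements of $(H_t-z)^{-1}$ between vectors of $\mathcal D$ continue meromorphically to the logarithmic cover of $0<|k|<k_0$.
\end{itemize}
Moreover, there is a set $\mathcal Z\subset[0,1)$, finite in every compact subinterval, with the following properties. Let $t\notin\mathcal Z$, and let $-\frac14-s_j^2$, $j=1,\dots,d$, be the eigenvalues of $A(\lambda)$ below $-\frac14$. There is $\Theta_0$ such that, for every $\Theta\ge\Theta_0$ and some $k_\Theta>0$:
\begin{itemize}
\item[ii.] The resonances in $\{|\arg k|\le\Theta,\ 0<|k|<k_\Theta\}$ are the zeros of a holomorphic function
\begin{equation}\label{D}
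D(k)=\sum_{\epsilon\in\{\pm1\}^d}C_\epsilon\,k^{-i(\epsilon_1s_1+\dots+\epsilon_ds_d)}+\Oo(|k|^\vartheta),
\end{equation}
with $\vartheta>0$ and $C_{(1,\dots,1)}C_{(-1,\dots,-1)}\ne0$. They all satisfy $|\arg k|<\Theta_0$.
\item[iii.] Counted as zeros of $D$, the number of these resonances with $|z-E_n|>\mu$ is
\[
\frac{s_1+\dots+s_d}{2\pi}\,|\log\mu|+\Oo(1),\qquad\mu\to0 .
\]
In particular, there are infinitely many if and only if $d\ge1$.
\item[iv.] If $d=1$, then apart from finitely many they are simple and form one sequence
\[
k_m=k_*\,e^{-\pi m/s_1}\big(1+\Oo(e^{-\pi\vartheta m/s_1})\big),\qquad k_*\ne0 .
\]
The corresponding energies satisfy
\[
\lim_{m\to\infty}\frac{z_m-E_n}{z_{m+1}-E_n}=e^{2\pi/s_1}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
Part i follows from Proposition \ref{cont} and \eqref{BC}. For the rest, it is enough to prove ii--iv for every noncritical $t\in[0,t_1]$ at which both $\B_{\Nn_\pm}$ are invertible, by Proposition \ref{mono}.

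For such $t$, the operator $K_t-w_0$ is injective on $\X$, and its range has codimension $N$. Choose $R_-:\C^N\to\Y$ onto a complement of the range. For $w$ near $w_0$, the operator $(K_t-w,R_-):\X\oplus\C^N\to\Y$ has a holomorphic inverse $(\Xi(w),\Lambda(w))$. The kernel of $\Lambda(w)$ is the range of $K_t-w$. So $\B(\kappa)$ is invertible exactly when
\[
D=\det\Big(\Lambda(w)\int_{C_\kappa}\mathsf E(\sigma)f_j(\sigma)\,d\sigma\Big)_{j=1,\dots,N}
\]
is nonzero, where $(f_j)$ is the basis of Proposition \ref{comp}.

Since $\Lambda$ and $\mathsf E$ are holomorphic, replacing the $f_j$ by their approximations and $w$ by $w_0$ costs $\Oo(|\kappa|^\vartheta)$. Expanding the first $d$ columns gives \eqref{D}. Up to nonzero factors, the two extreme coefficients are the same determinant computed with bases of $\Ss_{\Nn_+}$ and $\Ss_{\Nn_-}$. They are nonzero because $\B_{\Nn_\pm}$ are invertible.

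If $d=0$, then $D$ has a nonzero limit and we are done. Otherwise put $\xi=\log k$ and $s=s_1+\dots+s_d$. Choose $\Theta_0$ so that, for $\pm\im\xi\ge\Theta_0$, the term with $e^{\mp is\xi}$ is more than four times the sum of the moduli of the others. Then $D$ has no zeros with $\Theta_0\le|\im\xi|\le\Theta$ when $\re\xi$ is very negative. This proves ii.

Apply the argument principle to the rectangle $-T\le\re\xi\le-T_0$, $|\im\xi|\le\Theta$. Each horizontal side contributes $sT+\Oo(1)$ to the variation of $\arg D$. The function $D$ is bounded in every wider half strip, and bounded from below at the corners. So Jensen's formula bounds the variation on the vertical sides independently of $T$. The number of zeros is $sT/\pi+\Oo(1)$, and this is iii.

For $d=1$, the zeros of the two-term sum in \eqref{D} are simple and equally spaced by $\pi/s_1$ in $\xi$. Rouch\'e's theorem gives iv.
\end{proof}

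Whatever sheet the series lies on, it is visible at real energies.

\begin{corollary}\label{osc}
Let $t\notin\mathcal Z$ and $d\ge1$, where $\mathcal Z$ includes the exceptional values in the proof above. For all $\phi,\psi\in\mathcal D$ there is a quotient $Q(\xi)$ of two polynomials in $e^{\pm is_1\xi},\dots,e^{\pm is_d\xi}$ such that
\[
\langle\phi,(H_t-z)^{-1}\psi\rangle=Q(\log k)+\Oo(|k|^\vartheta)
\]
as $k\to0$ with bounded argument and $|D(k)|$ bounded from below. For some $\phi,\psi$, the function $Q$ is not constant. In particular, this applies to the boundary values on both sides of the threshold, $\arg k=0$ and $\arg k=-\pi/2$.
\end{corollary}

\begin{proof}
The operator $\mathcal J\B^{-1}$ is expressed by Cramer's rule through $\Xi(w)$, $\Lambda(w)$, the vectors $Jf_j$ and the integrals \eqref{Ek}, with denominator $D$. Replacing the $f_j$ by their approximations and $w$ by $w_0$ gives a meromorphic family in $\xi$ of the stated form, with the stated error.

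Its denominator is the sum in \eqref{D}, which has zeros by the argument principle as above. The approximations of the $f_j$ are linearly independent for every $\xi$. So the limit of $\mathcal J$ is injective by Lemma \ref{inj}, and these zeros are poles of the limiting family. By density, some matrix element has a pole.
\end{proof}

\begin{remark}
The union of the sets $\mathcal Z$ over all $n$ and all sectors is countable. By Lemma \ref{dip}, for every other mass ratio, infinitely many singlet and infinitely many triplet resonances with $L=0$ accumulate at every excited threshold.
\end{remark}

\begin{remark}
Each $\mathcal Z$ misses some interval $(0,t_0)$. So, for a given threshold and sector, the theorem holds for $H^-$ with every sufficiently large finite nuclear mass. Whether $t=0$ itself is exceptional remains open.
\end{remark}

\end{document}
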